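\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qtn}[thm]{Question}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Threefolds dominated by a ball quotient]{Products of three curves, the hypersurfaces of $\PP^{4}$ and a ball quotient.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked whether every algebraic variety has a deformation which is dominated by a quotient of the complex ball. We give a positive answer, with a regular map from a smooth compact quotient, for the smooth hypersurfaces of $\PP^{4}$ of every degree and for the products of three curves. The \'etale covers of a single ball quotient suffice for all of them. We also show that every product of three curves, and every abelian threefold, has arbitrarily small deformations which are birational to compact ball quotients. The main step is to uniformize the blow-up at one point of an abelian threefold by a lattice commensurable to a Deligne--Mostow lattice.
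\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$, and curves are smooth, projective and connected. A \emph{ball quotient} is a normal projective variety $\Gamma\bs\B_{n}$, where $\B_{n}$ is the unit ball of $\C^{n}$ and $\Gamma\subset PU(n,1)$ is a cocompact lattice. If $\Gamma$ has no torsion, we call it a \emph{ball manifold}. Our subject is the following problem (see \cite{Stover}, Question 1.1):

\begin{qtn}\label{qtn:Gromov}
{[}Gromov]. Let $V$ be a smooth projective variety. Is there a dominant regular map, or at least a dominant rational map, from a ball quotient to a deformation of $V$?
\end{qtn}

For curves, the answer is given by uniformization. For surfaces, Stover \cite{Stover} obtained the following result, using among other things an arrangement of elliptic curves due to Hirzebruch \cite{Hirzebruch}:

\begin{thm}\label{thm:Stover}
{[}Stover]. For all $g_{1},g_{2}\geq0$, there are curves of genera $g_{1},g_{2}$ whose product is birational to a ball quotient. The rational form of Question \ref{qtn:Gromov} has a positive answer for surfaces of Kodaira dimension at most $0$.
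\end{thm}

Much less is known in dimension $3$. The quotients constructed by Deligne and Mostow \cite{DM} are rational, and Deraux \cite{Deraux} showed that forgetting points gives maps from some of them to ball quotients of dimension $1$ or $2$. As far as we know, Question \ref{qtn:Gromov} was open, even in its rational form, for the hypersurfaces of large degree in $\PP^{4}$.

The relevant problem on curves was posed by Bogomolov and Tschinkel \cite{BT}, and has been solved recently (\cite{Buonerba}, Theorem C):

\begin{thm}\label{thm:Buonerba}
{[}Buonerba]. Let $C_{0}$ be the genus $2$ curve $y^{2}=z^{6}-1$. For every curve $C$ defined over $\Qb$, there is a connected finite \'etale cover of $C_{0}$ with a non-constant morphism to $C$.
\end{thm}

Let $\omega$ be a primitive cube root of unity and let $E=\C/\Z[\omega]$. We prove:

\begin{thm}\label{thm:main}
A) There is a cocompact arithmetic lattice $\Lambda\subset PU(3,1)$ such that $\Lambda\bs\B_{3}$ is isomorphic to the blow-up of $E^{3}$ at the origin.

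B) Let $g_{1},g_{2},g_{3}\geq0$. The triples of curves $(C_{1},C_{2},C_{3})$ such that $C_{1}\times C_{2}\times C_{3}$ is birational to an arithmetic ball quotient are dense, for the Euclidean topology, in the product of the moduli spaces of curves of genera $g_{1},g_{2},g_{3}$. The same holds in every moduli space of polarized abelian threefolds.

C) Fix a torsion free subgroup $\Lambda_{0}\subset\Lambda$ of finite index, and let $X$ be the ball manifold $\Lambda_{0}\bs\B_{3}$. For curves $C_{1},C_{2},C_{3}$, the following conditions are equivalent:
\begin{enumerate}
\item the three curves are defined over $\Qb$;
\item a finite \'etale cover of $X$ has a surjective morphism to $C_{1}\times C_{2}\times C_{3}$;
\item some ball quotient has a dominant rational map to $C_{1}\times C_{2}\times C_{3}$.
\end{enumerate}

D) Let $V$ be a smooth projective threefold of one of the following types:
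\begin{enumerate}
\item[(a)] a hypersurface of $\PP^{4}$, or more generally a complete intersection in $\PP^{N}$ of hypersurfaces of the same degree;
\item[(b)] a cyclic cover of $\PP^{3}$ branched over a smooth surface;
\item[(c)] a quotient of a product of three curves, or of an abelian threefold, by a finite group.
\end{enumerate}
Then a finite \'etale cover of $X$ has a surjective morphism to a deformation of $V$. For hypersurfaces, one can take the Fermat hypersurface as the deformation.
\end{thm}

Part B) is the three-dimensional counterpart of the first assertion of Theorem \ref{thm:Stover}, and part D) settles the regular form of Question \ref{qtn:Gromov} for the threefolds listed. We do not settle the question for arbitrary threefolds, nor for hypersurfaces of higher dimension.

Theorem \ref{thm:Buonerba} is used only in parts C) and D). The passage from products of curves to Fermat hypersurfaces goes back to Shioda and Katsura \cite{SK}, and we use it in the form given by Terasoma \cite{Terasoma}.

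We end this introduction with the facts that we need from \cite{DM}. Let $\mu=(\mu_{1},\dots,\mu_{6})$ be rational numbers in $(0,1)$ with sum $2$, such that no partial sum equals $1$. A $6$-tuple of points of $\PP^{1}$, weighted by the $\mu_{i}$, is \emph{stable} if each set of coinciding points has total weight less than $1$. The stable $6$-tuples form a principal $PGL_{2}(\C)$-bundle over a smooth projective threefold $Q_{\mu}$. When $\mu_{i}+\mu_{j}<1$, let $D_{ij}\subset Q_{\mu}$ be the divisor where the points $i$ and $j$ coincide, and put
\[
k_{ij}=(1-\mu_{i}-\mu_{j})^{-1}.
\]
Let $Q_{\mu}^{\circ}$ be the complement of these divisors.

\begin{thm}\label{thm:DM}
{[}Deligne, Mostow \cite{DM}, \S\S10--12]. Suppose that the $k_{ij}$ are integers. There is a cocompact lattice $\Gamma_{\mu}\subset PU(3,1)$ with $\Gamma_{\mu}\bs\B_{3}\simeq Q_{\mu}$. The quotient map $p:\B_{3}\to Q_{\mu}$ is an unramified covering over $Q_{\mu}^{\circ}$, and every component of $p^{*}D_{ij}$ has multiplicity $k_{ij}$.

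Let $d$ be the least common denominator of the $\mu_{i}$. The lattice $\Gamma_{\mu}$ is arithmetic if, for every unit $r\neq\pm1$ of $\Z/d\Z$, the fractional parts of the $r\mu_{i}$ add up to $1$ or $5$.
\end{thm}

We use the two weights
\[
\mu=\tfrac{1}{12}(3,3,3,5,5,5),\qquad\nu=\tfrac{1}{8}(3,3,1,3,3,3).
\]
Neither has a partial sum equal to $1$. The $k_{ij}$ are $2,3,6$ for $\mu$ and $2,4$ for $\nu$. The fractional parts of $5\mu$ are $\frac{1}{12}(3,3,3,1,1,1)$ and those of $3\nu$ are $\frac{1}{8}(1,1,3,1,1,1)$. In both cases the sum is $1$, and replacing $r$ by $-r$ changes it to $5$. Thus both lattices are arithmetic.

\section{The blow-up of $E^{3}$ as a ball quotient.}

We denote the six points by $x_{1},x_{2},x_{3},a,b,c$, in this order, and we index the divisors accordingly: $D_{12}$, $D_{1a}$, $D_{bc}$ and so on. For two points $x,y$ of $\PP^{1}$, let $[xy]$ be the determinant of their homogeneous coordinates. Let $L$ be the line $u+v+w=0$ of $\PP^{2}$. The cross-ratio of $x_{i},a,b,c$ is the point
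\[
\varphi_{i}=\bigl([x_{i}a][bc]:[x_{i}b][ca]:[x_{i}c][ab]\bigr)\in L.
\]
It is defined unless three of these four points coincide. If any three of them have total weight greater than $1$, we thus obtain a morphism $\varphi_{i}$ from the space of stable $6$-tuples to $L$. This is a forgetful map in the sense of \cite{Deraux}. Its fibres over the points $u=0$, $v=0$, $w=0$ are the reduced divisors
\begin{equation}\label{eq:fibres}
D_{ia}+D_{bc},\qquad D_{ib}+D_{ca},\qquad D_{ic}+D_{ab}.
\end{equation}

All our covers will come from the following lemma.

\begin{lem}\label{lem:lift}
Let $\Gamma\subset PU(3,1)$ be a cocompact lattice. Let $f_{i}:\B_{3}\to C_{i}$, $1\leq i\leq r$, be $\Gamma$-invariant holomorphic maps to curves. Suppose that $\Gamma\bs\B_{3}\to\prod C_{i}$ is surjective, and that the corresponding extension of function fields is trivial or purely transcendental. Let $\pi_{i}:C_{i}'\to C_{i}$ be a cover of degree $d_{i}$ such that, for every $q\in C_{i}$, each ramification index of $\pi_{i}$ over $q$ divides each multiplicity of the divisor $f_{i}^{*}(q)$.

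Then $f_{i}$ lifts to a holomorphic map $f_{i}':\B_{3}\to C_{i}'$. The stabilizer $\Gamma'\subset\Gamma$ of $(f_{1}',\dots,f_{r}')$ has index $d_{1}\cdots d_{r}$, and
\[
\C(\Gamma'\bs\B_{3})=\C(\Gamma\bs\B_{3})\otimes_{\C(\prod C_{i})}\C\bigl(\textstyle\prod C_{i}'\bigr).
\]
\end{lem}

\begin{proof}
Let $t$ be a local coordinate at $q\in C_{i}$, and let $e$ be a ramification index of $\pi_{i}$ over $q$. By hypothesis, $t\circ f_{i}$ is locally the $e$-th power of a holomorphic function, which is not identically zero. Hence the local lifts of $f_{i}$ to $C_{i}'$ form a locally constant sheaf whose stalks have $d_{i}$ elements. Since the ball is simply connected, there are exactly $d_{i}$ global lifts.

The group $\Gamma$ permutes these lifts, so $[\Gamma:\Gamma']\leq d_{1}\cdots d_{r}$. This index is the degree of $\C(\Gamma'\bs\B_{3})$ over $\C(\Gamma\bs\B_{3})$. On the other hand, the tensor product in the statement is a field, of degree $d_{1}\cdots d_{r}$ over $\C(\Gamma\bs\B_{3})$, and the maps $f_{i}'$ embed it in $\C(\Gamma'\bs\B_{3})$. The two fields are therefore equal.
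\end{proof}

In the rest of this section the weight is $\mu$: the points $x_{i}$ have weight $3/12$, and $a,b,c$ have weight $5/12$. We write $Q$ and $\Gamma$ for $Q_{\mu}$ and $\Gamma_{\mu}$. Three of the points $x_{i},a,b,c$ always weigh at least $13/12$, so that $\varphi_{1},\varphi_{2},\varphi_{3}$ are morphisms on $Q$.

We realize $E$ as the plane cubic
\[
y^{3}=uvw,\qquad u+v+w=0,
\]
with its origin $O$ over $u=0$. The projection $\rho:E\to L$ is the quotient by the group $\langle\omega\rangle$. It is totally ramified at the three points of the subgroup $F=\ker(1-\omega)$, which lie over $u=0$, $v=0$ and $w=0$.

\begin{prop}\label{prop:E3}
There is a lattice $\Lambda$ commensurable to $\Gamma$, and a $\Lambda$-invariant holomorphic map
\[
\alpha=(\alpha_{1},\alpha_{2},\alpha_{3}):\B_{3}\to E^{3}
\]
which identifies $\Lambda\bs\B_{3}$ with the blow-up of $E^{3}$ at the origin.
\end{prop}

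\begin{proof}
The proof has three steps. We first describe $Q$. We then pass to a cover of degree $27$, which is the blow-up of $E^{3}$ at three points. Finally, we divide by a translation of order $3$.

\begin{lem}\label{lem:Q}
The morphism $\varphi=(\varphi_{1},\varphi_{2},\varphi_{3}):Q\to L^{3}$ is the blow-up of the three points $(q,q,q)$, $q\in\rho(F)$.
\end{lem}

\begin{proof}
If $a,b,c$ are distinct, the $6$-tuple is stable unless $x_{1},x_{2},x_{3}$ are all equal to the same point among $a,b,c$. Thus $\varphi$ maps the complement of $D_{ab}\cup D_{bc}\cup D_{ca}$ isomorphically onto the complement of the three points.

On $D_{bc}$, no other point coincides with $b=c$. Near $D_{bc}$ we may therefore put $a=0$, $b=\infty$ and $c=1/\varepsilon$, with $\varepsilon\in\C$ and $x=(x_{1},x_{2},x_{3})\in\C^{3}$. Stability requires $x\neq0$, and the pair $(x,\varepsilon)$ is defined up to $(x,\varepsilon)\sim(\lambda x,\lambda^{-1}\varepsilon)$. In a suitable affine coordinate on $L$, the map $\varphi$ is $(x,\varepsilon)\mapsto\varepsilon x$. This is the blow-up of the origin of $\C^{3}$. The divisors $D_{ab}$ and $D_{ca}$ are treated in the same way.
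\end{proof}

By (\ref{eq:fibres}) and Theorem \ref{thm:DM}, the multiplicities of $\varphi_{i}\circ p$ over the branch points of $\rho$ are $3$ and $6$. Lemma \ref{lem:lift} provides maps
\[
z_{i}:\B_{3}\to E,\qquad\rho\circ z_{i}=\varphi_{i}\circ p.
\]
The group $\Gamma$ acts on $z=(z_{1},z_{2},z_{3})$ through a homomorphism $\Gamma\to\langle\omega\rangle^{3}$. By the same lemma, its kernel $\Gamma_{1}$ has index $27$, so this homomorphism is onto, and $\Gamma_{1}\bs\B_{3}$ is the normalization of $Q$ in the field $\C(E^{3})$.

Let $Z$ be the blow-up of $E^{3}$ at the three points $(P,P,P)$, $P\in F$. Near such a point, the map $E^{3}\to L^{3}$ is given in suitable coordinates by $(s_{1},s_{2},s_{3})\mapsto(s_{1}^{3},s_{2}^{3},s_{3}^{3})$. The three cubes have no common zero on the exceptional plane, and they define a finite endomorphism of this plane. By Lemma \ref{lem:Q}, we obtain a finite morphism $Z\to Q$. As $Z$ is normal, it follows that
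\[
\Gamma_{1}\bs\B_{3}\simeq Z.
\]

Now let $\sigma$ be the automorphism of $Q$ that replaces $(a,b,c)$ by $(b,c,a)$.

\begin{lem}\label{lem:sigma}
The automorphism $\sigma$ lifts to an automorphism $\tilde{\sigma}$ of $\B_{3}$. Such a lift normalizes $\Gamma$ and satisfies $\tilde{\sigma}^{3}\in\Gamma$.
\end{lem}

\begin{proof}
The open set $U=p^{-1}(Q^{\circ})$ is the complement of a divisor in a simply connected manifold, so $\pi_{1}(U)$ is generated by meridians. As the covering $U\to Q^{\circ}$ is Galois, $\pi_{1}(U)$ is the normal subgroup of $\pi_{1}(Q^{\circ})$ generated by the $k_{ij}$-th powers of the meridians of the $D_{ij}$. The points $a,b,c$ have the same weight, hence $\sigma$ preserves this subgroup and lifts to $U$. The lift and its inverse are bounded. By Riemann's extension theorem and the maximum principle, they extend to mutually inverse automorphisms of $\B_{3}$. The last assertions hold because $\Gamma$ is the Galois group of $U\to Q^{\circ}$ and $\sigma^{3}=1$.
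\end{proof}

The automorphism $\sigma$ permutes cyclically the three coordinates of each $\varphi_{i}$. This permutation is induced by the automorphism
\[
T(u:v:w:y)=(v:w:u:y)
\]
of $E$. Since $T$ has order $3$, it is the multiplication by a cube root of unity followed by the translation by $\tau=T(O)$, and $\tau$ is a non-zero point of $F$. The maps $z_{i}\circ\tilde{\sigma}$ and $T\circ z_{i}$ have the same composition with $\rho$. As $\omega\tau=\tau$, we get
\[
z_{i}\circ\tilde{\sigma}=\zeta_{i}z_{i}+\tau,\qquad\zeta_{i}\in\langle\omega\rangle.
\]
Because $\Gamma\to\langle\omega\rangle^{3}$ is onto, we can choose the lift $\tilde{\sigma}$ so that $\zeta_{1}=\zeta_{2}=\zeta_{3}=1$. Then $\tilde{\sigma}$ normalizes $\Gamma_{1}$ and $\tilde{\sigma}^{3}\in\Gamma_{1}$.

The group $\Lambda$ generated by $\Gamma_{1}$ and $\tilde{\sigma}$ is a lattice containing $\Gamma_{1}$ with index $3$, and $\Lambda\bs\B_{3}$ is the quotient of $Z$ by the translation $(\tau,\tau,\tau)$. Put
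\[
\alpha_{1}=z_{1}-z_{2},\qquad\alpha_{2}=z_{2}-z_{3},\qquad\alpha_{3}=z_{3}-\omega z_{1}.
\]
These formulas define an isogeny of $E^{3}$ with kernel $\{(P,P,P):P\in F\}$. This kernel is generated by $(\tau,\tau,\tau)$, and it is also the centre of the blow-up $Z\to E^{3}$. Hence $\alpha$ identifies $\Lambda\bs\B_{3}$ with the blow-up of $E^{3}$ at the origin.
\end{proof}

This proves part A) of Theorem \ref{thm:main}. The property that allows us to reach curves of higher genus is that each of the three maps $\alpha_{i}$ has a double fibre:

\begin{prop}\label{prop:double}
For $i=1,2,3$, every component of the divisor $\alpha_{i}^{*}(O)$ on $\B_{3}$ has multiplicity $2$.
\end{prop}

\begin{proof}
Let $i\neq j$. We prove the assertion for each of the three divisors
\[
M_{\zeta}=(z_{i}-\zeta z_{j})^{*}(O),\qquad\zeta\in\langle\omega\rangle.
\]
The diagonal $\Delta$ of $L\times L$ has equation $uv'-vu'=0$. Its pull-back by $(\varphi_{i},\varphi_{j})$ has equation
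\[
[bc][ca]\bigl([x_{i}a][x_{j}b]-[x_{i}b][x_{j}a]\bigr)=[bc][ca][ab][x_{i}x_{j}]=0.
\]
Its pull-back to $E\times E$ is the sum of the graphs of the three elements of $\langle\omega\rangle$. Therefore
\begin{equation}\label{eq:sum}
M_{1}+M_{\omega}+M_{\omega^{2}}=p^{*}(D_{ij}+D_{ab}+D_{bc}+D_{ca}).
\end{equation}
Let $H$ be a component of this divisor.

Suppose that $H$ lies over $D_{ij}$. Its multiplicity in (\ref{eq:sum}) is $2$. At a general point of $H$, the value of $z_{j}$ is not in $F$, by (\ref{eq:fibres}). So $H$ belongs to exactly one of the $M_{\zeta}$, and it has multiplicity $2$ there.

Suppose that $H$ lies over $D_{bc}$; the two remaining cases are the same. Its multiplicity in (\ref{eq:sum}) is $6$. By (\ref{eq:fibres}), the maps $z_{i}$ and $z_{j}$ send $H$ to the same point $P\in F$. Let $s$ be a coordinate at $P$ in which $\omega$ acts by multiplication. Then $s^{3}$ is a coordinate on $L$ at $\rho(P)$. Again by (\ref{eq:fibres}), the functions $(s\circ z_{i})^{3}$ and $(s\circ z_{j})^{3}$ vanish to order $6$ along $H$. Hence each of the three functions $s\circ z_{i}-\zeta\,s\circ z_{j}$ vanishes to order at least $2$ along $H$. They are local equations of the $M_{\zeta}$ and their orders add up to $6$, so each order is $2$.
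\end{proof}

\section{Products of three curves as ball quotients.}

Let $E'$ be an elliptic curve. We say that a cover $C\to E'$ is \emph{admissible} if it is unramified outside the fibre over the origin, and if its ramification indices are at most $2$. Such covers are plentiful, by an argument which is standard for square-tiled surfaces:

\begin{lem}\label{lem:dense}
For every elliptic curve $E'$ and every $g\geq1$, the curves with an admissible map to $E'$ are dense in the moduli space of curves of genus $g$.
\end{lem}

\begin{proof}
Write $E'=\C/\Omega$. The subgroup $\Q\Omega$ is dense in $\C$. For $g=1$, the lattices contained in $\Q\Omega$ give a dense set of curves, each with an isogeny to $E'$.

Let $g\geq2$. Every curve $C$ of genus $g$ carries a holomorphic $1$-form $\eta$ with simple zeros. On the moduli space of such pairs $(C,\eta)$, the periods of $\eta$ on a basis of the homology of $C$ relative to the zeros of $\eta$ are local coordinates (\cite{Veech}). Thus the pairs whose relative periods lie in $\Q\Omega$ are dense. For such a pair, multiply $\eta$ by a positive integer so that these periods lie in $\Omega$. Integration of $\eta$ from one of its zeros then defines a map $C\to E'$. Its ramification points are the zeros of $\eta$; they have index $2$ and they are sent to the origin.
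\end{proof}

We can now obtain part B) of Theorem \ref{thm:main}.

\begin{prop}\label{prop:birational}
The products of curves of genera $g_{1},g_{2},g_{3}$ that are birational to arithmetic ball quotients are dense in moduli. So are the polarized abelian threefolds of any given type with this property.
\end{prop}

\begin{proof}
Suppose first that the three genera are positive. Let $C_{i}\to E$ be admissible covers. By Propositions \ref{prop:E3} and \ref{prop:double}, Lemma \ref{lem:lift} applies to $\Lambda$ and to the maps $\alpha_{i}$. It gives a subgroup $\Lambda'\subset\Lambda$ of finite index and a birational morphism
\begin{equation}\label{eq:product}
\Lambda'\bs\B_{3}\to C_{1}\times C_{2}\times C_{3}.
\end{equation}
We conclude by Lemma \ref{lem:dense}.

Suppose now that $g_{3}=0$. We use the weight $\nu$: the point $x_{3}$ has weight $1/8$, and the five others have weight $3/8$. As $9/8>1$, the maps $\varphi_{1}$ and $\varphi_{2}$ are morphisms on $Q_{\nu}$. The function field of $Q_{\nu}$ is generated over that of $L\times L$ by the cross-ratio $\varphi_{3}$, which is transcendental over it. By (\ref{eq:fibres}), all the multiplicities of $\varphi_{1}\circ p$ and $\varphi_{2}\circ p$ over the three points $uvw=0$ are equal to $4$. Lemma \ref{lem:lift} shows that $C_{1}\times C_{2}\times\PP^{1}$ is birational to the quotient of $\B_{3}$ by a subgroup of finite index of $\Gamma_{\nu}$, as soon as $C_{1}$ and $C_{2}$ are covers of $L$ branched only over these three points, with indices dividing $4$.

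In genus $0$, the curve $L$ itself is such a cover. For positive genus, let $E'$ be the normalization of the curve $y^{4}=uvw^{2}$, $u+v+w=0$. It is a cyclic cover of $L$ with indices $4,4,2$, so it has genus $1$. Choose its origin over $w=0$. Every admissible cover of $E'$ is then a cover of $L$ of the required kind, and Lemma \ref{lem:dense} applies again.

Finally, the period matrices with entries in $\Q(\omega)$ are dense in the Siegel upper half-space. For any type of polarization, the abelian threefold $A$ given by such a matrix has an isogeny $A\to E^{3}$. As the ball is simply connected, $\alpha$ lifts to $A$, and the number of lifts is the degree of the isogeny. By the comparison of degrees made in the proof of Lemma \ref{lem:lift}, the quotient of $\B_{3}$ by the stabilizer in $\Lambda$ of a lift is birational to $A$.
\end{proof}

If we ask only for a surjective morphism, we can say exactly which curves occur. This is part C) of Theorem \ref{thm:main}.

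\begin{prop}\label{prop:Qbar}
If the curves $C_{1},C_{2},C_{3}$ are defined over $\Qb$, their product is the image of a finite \'etale cover of $X$ under a morphism. Conversely, if their product is dominated by a ball quotient, they are defined over $\Qb$.
\end{prop}

\begin{proof}
Let us check that the curve $C_{0}$ of Theorem \ref{thm:Buonerba} is an admissible cover of $E$. Take the Weierstrass model $y^{2}=x^{3}-1$ of $E$. The map $(z,y)\mapsto(z^{2},y)$ is a double cover $C_{0}\to E$, branched over the two points with $x=0$. These are the non-zero points of $\ker(1-\omega)$. The composition with the isogeny $1-\omega$ is therefore admissible.

Let $C_{1},C_{2},C_{3}$ be defined over $\Qb$. By Theorem \ref{thm:Buonerba}, each $C_{i}$ is the image of an \'etale cover $\tilde{C}_{i}$ of $C_{0}$. The covers $\tilde{C}_{i}\to C_{0}\to E$ are admissible. By (\ref{eq:product}), there is a subgroup $\Lambda'\subset\Lambda$ of finite index with surjective morphisms
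\[
(\Lambda_{0}\cap\Lambda')\bs\B_{3}\to\Lambda'\bs\B_{3}\to\tilde{C}_{1}\times\tilde{C}_{2}\times\tilde{C}_{3}\to C_{1}\times C_{2}\times C_{3}.
\]
The first of these varieties is a finite \'etale cover of $X$.

Conversely, suppose that a ball quotient $Y$ dominates the product. Passing to a torsion free subgroup of finite index, we may assume that $Y$ is a ball manifold. Its dimension is at least $3$, so it is rigid by \cite{CV}. Being rigid and canonically polarized, it is defined over $\Qb$.

There is nothing to prove for a factor of genus $0$. If $C_{i}$ has positive genus, its Jacobian is a quotient of the Albanese variety of $Y$. Closed subgroups and homomorphisms of abelian varieties over $\Qb$ do not change under extension of scalars to $\C$. Hence the Jacobian of $C_{i}$ and its principal polarization are defined over $\Qb$. By Torelli's theorem, so is $C_{i}$.
\end{proof}

\section{The hypersurfaces of $\PP^{4}$ as images of ball quotients.}

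Let $N\geq4$ and $d\geq1$ be integers. Choose distinct rational numbers $a_{0},\dots,a_{N}$, and put $c_{j}=\prod_{l\neq j}(a_{j}-a_{l})^{-1}$. Let $V_{d,N}\subset\PP^{N}$ be defined by the $N-3$ equations
\[
\sum_{j=0}^{N}c_{j}a_{j}^{k}X_{j}^{d}=0,\qquad0\leq k\leq N-4.
\]
For $N=4$, this is the Fermat hypersurface of degree $d$, up to a scaling of the coordinates. The following fact is known (see \cite{Terasoma}); we include its short proof.

\begin{lem}\label{lem:Fermat}
The variety $V_{d,N}$ is a smooth complete intersection of dimension $3$. There is a curve $C$ defined over $\Qb$ and a surjective morphism $C^{3}\to V_{d,N}$.
\end{lem}

\begin{proof}
By Lagrange interpolation, the equations of $V_{d,N}$ express that
\[
(X_{0}^{d},\dots,X_{N}^{d})=(R(a_{0}),\dots,R(a_{N}))
\]
for a non-zero polynomial $R$ of degree at most $3$. At a point of $V_{d,N}$, at most three coordinates vanish. Any $N-3$ non-vanishing coordinates give a minor of the Jacobian matrix which is a non-zero multiple of a Vandermonde determinant. So $V_{d,N}$ is a smooth complete intersection of dimension $3$, and in particular it is irreducible.

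Consider the line of $\PP^{N}$ parametrized by $(s:t)\mapsto(s-a_{j}t)_{0\leq j\leq N}$. Let $C$ be the normalization of a component of its preimage under the map that raises the coordinates to the $d$-th power. This curve is defined over $\Qb$. It comes with a map $(y_{0}:\dots:y_{N})$ to $\PP^{N}$, and at most one $y_{j}$ vanishes at any given point. As $N+1>3$, the formula
\[
X_{j}=y_{j}(P_{1})\,y_{j}(P_{2})\,y_{j}(P_{3})
\]
defines a morphism $C^{3}\to\PP^{N}$. If $P_{m}$ lies over $(s_{m}:t_{m})$, the image point belongs to $V_{d,N}$, with
\[
R(\xi)=(s_{1}-t_{1}\xi)(s_{2}-t_{2}\xi)(s_{3}-t_{3}\xi).
\]
This point determines $R$ up to a scalar, hence it determines the three points $(s_{m}:t_{m})$ up to order. The morphism has therefore finite fibres, and its image is $V_{d,N}$.
\end{proof}

It remains to deduce part D) of Theorem \ref{thm:main}.

\begin{prop}
Let $V$ be a threefold of type (a), (b) or (c). Then a deformation of $V$ is the image of a finite \'etale cover of $X$ under a morphism.
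\end{prop}

\begin{proof}
By Proposition \ref{prop:Qbar}, it is enough to find a deformation of $V$ which is the image, under a morphism, of a product of three curves defined over $\Qb$.

(a) The smooth complete intersections of $N-3$ hypersurfaces of degree $d$ in $\PP^{N}$ form a connected family. This family contains $V_{d,N}$, and we apply Lemma \ref{lem:Fermat}.

(b) A cyclic cover of degree $m$ branched over a smooth surface of degree $d$, where $m$ divides $d$, deforms to the cover
\[
W^{m}+X_{0}^{d}+X_{1}^{d}+X_{2}^{d}+X_{3}^{d}=0.
\]
The substitution $W=X_{4}^{d/m}$ defines a surjective morphism from the Fermat hypersurface of degree $d$ onto this cover.

(c) If $C$ is a curve which generates an abelian threefold $A$, the sum map $C^{3}\to A$ is surjective. So in both cases there is a surjective morphism $C_{1}\times C_{2}\times C_{3}\to V$, with curves defined over $\C$. The curves, the variety $V$ and the morphism are defined over a finitely generated $\Qb$-subalgebra of $\C$. After a localization, they extend to smooth projective families with connected fibres over its spectrum $S$, together with a surjective $S$-morphism. The variety $S$ is geometrically irreducible, and the fibre over any point of $S(\Qb)$ gives the required deformation of $V$.
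\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} F. Bogomolov, Y. Tschinkel, \emph{Couniformization of curves over number fields}, in: Geometric methods in algebra and number theory, Progr. Math. 235, Birkh\"auser, 2005, 43--57.

\bibitem{Buonerba} F. Buonerba, \emph{Belyi maps with bounded ramification and universal curves}, arXiv:2612.27302.

\bibitem{CV} E. Calabi, E. Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. 71 (1960), 472--507.

\bibitem{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{Deraux} M. Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata 150 (2011), 377--389.

\bibitem{Hirzebruch} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266 (1984), 351--356.

\bibitem{SK} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979), 97--115.

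\bibitem{Stover} M. Stover, \emph{Products of curves as ball quotients}, arXiv:2312.05699.

\bibitem{Terasoma} T. Terasoma, \emph{Complete intersections of hypersurfaces: the Fermat case and the quadric case}, Japan. J. Math. 14 (1988), 309--384.

\bibitem{Veech} W. A. Veech, \emph{Moduli spaces of quadratic differentials}, J. Analyse Math. 55 (1990), 117--171.

\end{thebibliography}

\end{document}
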